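\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem*{thm}{Theorem}
\newtheorem*{ratthm}{Rationality Theorem}
\newtheorem*{cdt}{Unbounded Denominators Theorem}
\newtheorem{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{conven}{Conventions}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bt}{\bar{\tau}}
\newcommand{\bq}{\bar{q}}
\newcommand{\bh}{\bar{h}}
\newcommand{\bc}{\bar{c}}
\newcommand{\bz}{\bar{z}}
\newcommand{\bw}{\bar{w}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
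\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{OPE-Exponents and Rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anderson and Moore call a conformal field theory rational if its partition
function is a finite sum of holomorphically factorized terms.
They showed that the weights of such a theory are rational numbers.
We prove a converse:
a modular invariant theory whose weights lie in finitely many classes
modulo $\Z$ is rational.
The classes may a priori be irrational, and unitarity is not needed.
Thus a theory is rational iff its energy levels have a minimal spacing.
We extend the result to theories with currents and show that it implies
finiteness of the number of primary fields if the chiral algebra has
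Cardy growth.
We also show that a rational model can be an OPE-algebra only if all its
primary fields are simple currents.
\end{abstract}

\maketitle

\section{Introduction}
\label{S:intro}

The operator product expansion (OPE) of two fields of a conformal field
theory (CFT) is a series in $z,\bz$ with real exponents.
Algebraic approaches to CFT impose finiteness conditions on these exponents.
In the OPE-algebras of Kapustin, Orlov \cite{KO} and Rosellen \cite{R},
the exponents of any single OPE lie in finitely many classes modulo $\Z$.
The basic examples are the sigma models $V(T)$ of flat tori.
Rosellen expected minimal models and WZW-models to be examples as well.
Moriwaki's full vertex operator algebras \cite{M} allow arbitrary
exponents and are meant to cover all CFTs with discrete spectrum.
In this paper we determine the theories that have only finitely many classes
of exponents altogether.

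Anderson and Moore \cite{AM} call a CFT rational if its partition
function has the form $\sum_{i=1}^k f_i(\tau)g_i(\bt)$.
They proved that the central charge and the weights are then rational numbers,
see also Vafa \cite{V}.
For strongly rational vertex operator algebras this is a theorem of
Dong, Li, Mason \cite{DLM}, and the characters are modular functions for a
congruence subgroup by Dong, Lin, Ng \cite{DLN}.
Calegari, Dimitrov, and Tang \cite{CDT} derived the congruence property
from the integrality of the coefficients alone.
All these results start from a finite-dimensional representation of the
modular group.
A converse has to produce such a representation from the weights.
To our knowledge this has been possible only where the theories are
classified, as for unitary theories with $c<1$ and, by recent work of
Eberhardt and Levine \cite{EL}, with $c=1$.

In section \ref{S:rat} we prove the converse for all central charges.
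{\it If the weights of a modular invariant CFT lie in finitely many classes
modulo $\Z$ then its partition function is a finite sum of products of
modular functions for a congruence subgroup.}
In particular, the weights are rational.
It follows that an irrational CFT has distinct energy levels that are
arbitrarily close, and that its time evolution is never periodic.
The proof uses only that the multiplicities are integers.
An example in section \ref{S:part} shows that this cannot be dropped.

The hypothesis says that $\tau\mapsto\tau+1$ satisfies a polynomial equation.
By modular invariance the same is true of a parabolic element fixing the cusp $0$.
In section \ref{S:rec} we show that such a relation improves the Schwarz
lemma by an exponential factor.
In section \ref{S:rank} we deduce that all large minors of the matrix of
multiplicities are integers of absolute value less than $1$.
Determinant arguments of this kind go back to Borel and P\'olya.
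The idea of playing integrality against a second cusp comes from \cite{CDT}.
There the local monodromy has finite order and the functions descend
to a Riemann surface that is larger than the disc.
For irrational weights no such surface is available,
and the estimate of section \ref{S:rec} takes its place.

In general the theories $V(T)$ have infinitely many classes of weights.
In section \ref{S:curr} we treat unitary theories whose weights fall into
finitely many classes after subtracting the contribution of abelian
currents. We show that their partition functions are finite sums of
lattice theta functions times rational partition functions.

One often calls a CFT rational if it has finitely many primary fields
with respect to its chiral algebras.
In section \ref{S:chiral} we obtain this stronger conclusion for unitary
theories whose chiral algebra has the growth given by Cardy's formula.
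We do not know whether this hypothesis can be removed.

In section \ref{S:opea} we return to OPE-algebras.
The fields of a rational model have finitely many classes of exponents,
but we show that they are local in the sense of Kapustin and Orlov only if all
irreducible modules of the chiral algebra are simple currents.
So the Ising model is not an OPE-algebra, contrary to the expectation in \cite{R}.

\begin{conven}
The ground field is $\C$ and $\N:=\Z_{\geq0}$.
A {\it class} is a coset of $\Z$ in $\R$.
The variables $\tau,\bt$ are independent and range over the upper half
plane $\bbH$. We write $q^{\al}:=e^{2\pi i\al\tau}$ and
$\bq^{\al}:=e^{2\pi i\al\bt}$.
Let $\Gamma:=SL_2(\Z)$, let $\eta$ be Dedekind's function, and
$j=q^{-1}+744+\dots$.
A {\it modular function} is a holomorphic function on $\bbH$
that is invariant under a congruence subgroup of $\Gamma$ and meromorphic at the cusps.
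\end{conven}

\section{Partition Functions}
\label{S:part}

We isolate the properties of partition functions that will be used and
show by an example that integrality is essential.

\medskip

We use full vertex operator algebras as defined in \cite{M,AMT} and call them
{\it CFTs}.
A CFT is a vector space $F=\bigoplus F_{h,\bh}$ with a vacuum $1\in F_{0,0}$,
two commuting Virasoro fields of central charges $c,\bc\in\R$, and a field
$a(z,\bz)$ for any $a\in F$.
The {\it weights} $h,\bh$ are the eigenvalues of $L_0,\bar{L}_0$.
They are non-negative, $h-\bh\in\Z$, and
$\bigoplus_{h+\bh\leq E}F_{h,\bh}$ is finite-dimensional for any $E$.
The two products and the iterate of two fields are expansions of one real
analytic function. For unitarity see \cite{AMT}.
A unitary CFT is simple iff $F_{0,0}=\C1$.

\begin{defi}
A {\it counting series} is a series
$$
Z(\tau,\bt)
\; =\;
\sum_{\al,\be\in\R}\, n(\al,\be)\, q^{\al}\bq^{\be},
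\qquad n(\al,\be)\in\Z,
$$
that converges absolutely on $\bbH^2$ and whose exponents $\al,\be$ are
bounded below, with $\al-\be$ lying in a single class.
It is {\it invariant} if $Z(-1/\tau,-1/\bt)=Z(\tau,\bt)$.
It is {\it finite} if the exponents $\al$ lie in finitely many classes.
It is {\it rational} if it is a finite sum of products $f(\tau)g(\bt)$.
\end{defi}

A CFT is {\it modular invariant} if
$Z=\tr_F q^{L_0-c/24}\bq^{\bar{L}_0-\bc/24}$ is an invariant counting series.
It suffices to check convergence and invariance when $-\bt$ is the complex
conjugate of $\tau$, because these points form a maximal totally real
submanifold.

The {\it left coefficients} of a counting series are the functions
\begin{equation}
\label{E:mean}
f_{\be}(\tau)
\; :=\;
\sum_{\al}n(\al,\be)q^{\al}
\; =\;
\lim_{X\to\infty}\frac{1}{2X}\int_{-X}^{X}
Z(\tau,x+i)\,e^{-2\pi i\be(x+i)}\,dx.
\end{equation}
The {\it right coefficients} are defined in the same way.
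The exponents of $f_{\be}$ lie in one class.
Hence a finite counting series can be written as
\begin{equation}
\label{E:blocks}
Z
\; =\;
\sum_{i=1}^r\: q^{\al_i}\bq^{\be_i}\,\Phi_i(q,\bq),
\qquad \Phi_i\in\Z[[q,\bq]],
\end{equation}
where the $\al_i$ lie in distinct classes, so do the $\be_i$, and
$\Phi_i$ converges for $|q|,|\bq|<1$.

Without integrality, finite invariant series need not be rational.
Let $u$ be the holomorphic map from $\bbH$ to the unit disc obtained by
Schwarz reflection from the conformal map of a $(2,3,\infty)$-triangle onto a
$(2,3,7)$-triangle. We normalize it so that $u\in q^{1/7}\R[[q]]$.
It is equivariant for a homomorphism from $\Gamma$ to the isometry group of
the disc. Therefore
$$
\frac{u'(\tau)\,u'(\bt)}{(1-u(\tau)u(\bt))^2\;\eta(\tau)^4\eta(\bt)^4}
$$
is invariant. Its exponents lie in the seven classes of $\frac17\Z-\frac16$.
Expanding the denominator shows that it is not a finite sum of products.

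\section{Recurrent Functions}
\label{S:rec}

We prove an improved Schwarz lemma for functions that satisfy a linear
recurrence at the cusp $0$ and apply it to series with integer coefficients.

\medskip

Fix a monic polynomial $P(x)=\sum_{k=0}^rp_kx^k\in\C[x]$ of degree $r\geq1$.

\begin{defi}
A holomorphic function $f$ on $\bbH$ is {\it recurrent} if
$$
\sum_{k=0}^r\: p_k\, f\Big(\frac{-1}{\tau+k}\Big)\; =\; 0.
$$
For $\al\in\R$, let $\cR_{\al}$ be the space of holomorphic functions
$\phi$ on the unit disc such that $q^{\al}\phi(q)$ is recurrent.
\end{defi}

For $0<\rho<1$ and $\phi=\sum a_nq^n$, define
$\|\phi\|_{\rho}^2:=\sum|a_n|^2\rho^{2n}$.
In general one only has $|a_n|\leq\rho^{-n}\|\phi\|_{\rho}$.

\begin{prop}
\label{P:schwarz}
There exist $\rho\in(0,1)$, $\de>0$, and $C>1$, depending only on $P$,
such that for any $\al\in\R$ and any
$\phi=aq^n+O(q^{n+1})\in\cR_{\al}$ we have
$$
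|a|\;\leq\; C^{1+|\al|}\,e^{-\de n}\,\|\phi\|_{\rho}.
$$
\end{prop}

The point is that the recurrence expresses the values of $\phi$ on some arc
through values closer to the origin, where $\phi$ is exponentially smaller.

\begin{proof}
Let $f:=q^{\al}\phi$.
For $\si\in\bbH$, define $\si_k:=-1/(k-r-1/\si)$.
The recurrence at $\tau=-1/\si-r$ reads
\begin{equation}
\label{E:rec}
f(\si)\; =\; -\sum_{k<r}\, p_k\,f(\si_k).
\end{equation}
If $\si=-1/(i+r)$ then $\si$ has imaginary part $y:=1/(1+r^2)$ and
$\im\si_k=1/(1+k^2)>y$ for $0\leq k<r$.
By continuity there exist $y'>y$ and a segment $I$ of length $\omega\in(0,1)$
on the line $\im\si=y$ such that $y'\leq\im\si_k\leq2$ for $\si\in I$ and $k<r$.
Define $\de:=\pi\omega(y'-y)$ and choose $\rho<1$ with
$\rho>e^{-2\pi y}$ and $\rho\geq e^{-\de}$.

For $|q|\leq e^{-2\pi y}$ we have
$|\phi(q)|\leq C_1\|\phi\|_{\rho}\,(|q|/\rho)^n$ where
$C_1:=(1-e^{-2\pi y}/\rho)^{-1}$.
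Applying this at the points $\si_k$ and using \eqref{E:rec} we get
$$
|\phi(e^{2\pi i\si})|
\;\leq\;
C_1\,e^{4\pi|\al|}\sum_{k<r}|p_k|\;\|\phi\|_{\rho}\,(e^{-2\pi y'}/\rho)^n,
\qquad \si\in I.
$$
Choose $C\geq e^{4\pi}$ with $C\geq C_1\sum_{k\leq r}|p_k|$.
Then on the circle $|q|=e^{-2\pi y}$ the holomorphic function
$\psi:=\phi/q^n$ is bounded by $B:=C^{1+|\al|}\|\phi\|_{\rho}\,\rho^{-n}$.
On an arc that makes up the fraction $\omega$ of this circle it is bounded by
$Be^{-2\pi(y'-y)n}$.
Since $\log|\psi|$ is subharmonic we obtain
$|a|=|\psi(0)|\leq Be^{-2\de n}$.
The claim follows from $\rho^{-1}\leq e^{\de}$.
\end{proof}

From now on $\rho,\de,C$ are as in Proposition \ref{P:schwarz} and
$\|\phi\|:=\|\phi\|_{\rho}$.

\begin{prop}
\label{P:det}
Let $\phi_1,\dots,\phi_k\in\cR_{\al}\cap\Z[[q]]$ be linearly independent.
Let $n_1<\dots<n_k$ be the orders of vanishing at $0$ of the non-zero elements of their
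span. Then the coefficients of $q^{n_i}$ in $\phi_l$ form an invertible matrix and
$$
\de\,\sum_{i}n_i
\;\leq\;
k(1+|\al|)\log C\;+\;\sum_{l}\log\|\phi_l\|.
$$
\end{prop}

\begin{proof}
The span is filtered by the order of vanishing.
Hence it has an orthonormal basis of the form
$\psi_i=a_iq^{n_i}+O(q^{n_i+1})$ with $a_i\neq0$.
Write $\phi_l=\sum_iu_{li}\psi_i$.
The coefficient matrix of the $\psi_i$ is triangular.
So the coefficient matrix of the $\phi_l$ has determinant
$\det(u)\prod a_i$. This is a non-zero integer.
Hadamard's inequality and Proposition \ref{P:schwarz} give
\[
1\;\leq\;|\det(u)|\,\prod_i|a_i|
\;\leq\;
\prod_l\|\phi_l\|\;\prod_iC^{1+|\al|}e^{-\de n_i}.
\qedhere
\]
\end{proof}

\section{Finite Rank}
\label{S:rank}

We bound the minors of a double series that is recurrent in both variables
and deduce that finite invariant counting series are rational.

\medskip

Let $\Phi=\sum_{m,n\in\N}a_{mn}q^m\bq^n\in\Z[[q,\bq]]$ converge for $|q|,|\bq|<1$.
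Its {\it columns} are the series $\phi_n:=\sum_ma_{mn}q^m$ and its
{\it rows} are the series $\sum_na_{mn}\bq^n$.
Define $\theta:=\max(\rho,e^{-\de/2})$ and $|\Phi|:=\sum|a_{mn}|\theta^{m+n}$.
For a finite subset $I\subset\N$, let $\Sigma I$ be the sum of its elements.

\begin{prop}
\label{P:minor}
Let $\Phi\neq0$ have its columns in $\cR_{\al}$ and its rows in $\cR_{\be}$.
Define
$$
D\; :=\;\frac{2}{\de}\,\big((2+|\al|+|\be|)\log C+2\log|\Phi|\big).
$$
If $(a_{mn})$ has a non-zero $k\times k$-minor then it has one whose index sets
$I,J$ satisfy $\Sigma I+\Sigma J\leq kD$.
In particular, $(a_{mn})$ has rank at most $D+1$.
\end{prop}

\begin{proof}
Choose a non-zero $k\times k$-minor with row indices $I$ and column
indices $J$ such that $\Sigma I+\Sigma J$ is minimal.
The columns $\phi_n$, $n\in J$, are linearly independent and
$\|\phi_n\|\leq|\Phi|\,\theta^{-n}\leq|\Phi|\,e^{\de n/2}$.
Apply Proposition \ref{P:det} to them and let $I':=\{n_1,\dots,n_k\}$.
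The minor with indices $I',J$ is non-zero. Thus $\Sigma I\leq\Sigma I'$ and
$$
\de\,\Sigma I
\;\leq\;
k(1+|\al|)\log C+k\log|\Phi|+\frac{\de}{2}\,\Sigma J.
$$
The same argument applied to the rows gives this inequality with
$I,\al$ and $J,\be$ interchanged.
The sum of the two inequalities is $\Sigma I+\Sigma J\leq kD$.
Finally, $\Sigma I+\Sigma J\geq k(k-1)$.
\end{proof}

We call a finite counting series $Z$ {\it recurrent} if $Z(\cdot,\bt)$ and
$Z(\tau,\cdot)$ are recurrent for all $\tau,\bt$.
Comparing coefficients shows that its left and right coefficients are
then recurrent.
In the notation of \eqref{E:blocks}, the left coefficient $f_{\be_i+n}$ is
$q^{\al_i}$ times the $n$-th column of $\Phi_i$, and similarly for the rows.
So Proposition \ref{P:minor} applies to each $\Phi_i$.

\begin{defi}
A space of holomorphic functions on $\bbH$ is {\it integral} if it is
finite-dimensional, stable under $\Gamma$, and spanned by functions that lie in
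$q^{\al}\Z[[q]]$ for various $\al\in\R$.
\end{defi}

\begin{prop}
\label{P:rank}
Let $Z_1,\dots,Z_m$ be finite counting series such that
$Z_i(-1/\tau,-1/\bt)=\sum_lS_{il}\,Z_l(\tau,\bt)$ for some $S_{il}\in\C$.
Then their left and right coefficients span integral spaces
$\cV$ and $\bar{\cV}$, and $Z_i\in\cV\otimes\bar{\cV}$.
\end{prop}

\begin{proof}
Let $P$ vanish at $e^{2\pi i\al}$ and $e^{2\pi i\be}$
for all exponents $\al,\be$ of all $Z_l$.
Then
$$
\sum_kp_k\,Z_i\Big(\frac{-1}{\tau+k},\,\bt\Big)
\; =\;
\sum_lS_{il}\sum_kp_k\,Z_l(\tau+k,\,-1/\bt)
\; =\;0,
$$
and likewise in the second variable. Thus $Z_i$ is recurrent.
By Proposition \ref{P:minor}, all coefficient matrices in
\eqref{E:blocks} have finite rank.
Hence $\cV,\bar{\cV}$ are finite-dimensional and $Z_i\in\cV\otimes\bar{\cV}$.

By \eqref{E:mean}, $\cV$ is also the span of the functions $Z_i(\cdot,\bt)$.
So it is stable under $\tau\mapsto-1/\tau$.
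It is stable under $\tau\mapsto\tau+1$ because the left coefficients are
eigenvectors of this map. The same holds for $\bar{\cV}$.
\end{proof}

\section{The Rationality Theorem}
\label{S:rat}

We show that integral spaces consist of modular functions and prove the
main theorem.

\medskip

The following result is the main theorem of \cite{CDT}.

\begin{cdt}
Let $f\in\Z[[q^{1/N}]]$ be a holomorphic function on $\bbH$ that is a modular
form of integral weight for a subgroup of finite index in $\Gamma$,
meromorphic at the cusps.
Then $f$ is a modular form for a congruence subgroup. \hfill $\square$
\end{cdt}

The next proposition is essentially known.
Part i) follows the argument of Anderson and Moore \cite{AM},
part ii) is a form of the result of \cite{CDT} on vector-valued modular forms,
and part iii) is the Galois symmetry of Coste and Gannon \cite{CG}.
We include a proof because Proposition \ref{P:det} makes it short.

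\begin{prop}
\label{P:int}
Let $\cV$ be an integral space and $0\neq f\in\cV\cap q^{\al}\Z[[q]]$.
\begin{enumerate}
\item[i)]
The number $\al$ is rational.
\item[ii)]
All elements of $\cV$ are modular functions.
\item[iii)]
If $N$ is the denominator of $\al$ and $\ell$ is prime to $N$ then
$e^{2\pi i\ell^2\al}$ is an eigenvalue of $\tau\mapsto\tau+1$ on $\cV$.
\end{enumerate}
\end{prop}

\begin{proof}
i)\:
The derivation $\partial:=d/dj$ commutes with $\Gamma$.
Let $d:=\dim\cV$. There is a unique equation
$\partial^dg+\sum_{k<d}R_k\,\partial^kg=0$ with meromorphic
coefficients on $\bbH$ whose solution space is $\cV$.
By uniqueness the $R_k$ are $\Gamma$-invariant.
They are quotients of minors of the Wronskian matrix of a basis
of functions in $q^{\al_i}\Z[[q]]$, hence meromorphic at $q=0$.
Thus $R_k\in\C(j)$.

Write $f=q^{\al}\phi$. Since
$\partial f=q^{\al}(q\,dj/dq)^{-1}(\al+q\,d/dq)\phi$,
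the equation for $f$ is an identity in $\C((q))$.
Apply a field automorphism $\si$ of $\C$ to its coefficients.
It fixes $\phi$ and $j$.
With $\ep:=\si(\al)-\al$ we find that $q^{\ep}f$ solves an equation of
order $d$ over $\C(j)$. So do all its $\Gamma$-translates.
Hence there is a non-trivial relation
$$
\sum_{k=0}^d\: c_k\,e^{-2\pi i\ep/(\tau+k)}\,f\Big(\frac{-1}{\tau+k}\Big)
\; =\;0.
$$
Let $bq^{\la}$ be the leading term of $f(-1/\tau)\in\cV$.
Dividing the relation by it we see that
$\sum_kc_k\,e^{2\pi ik\la}\,e^{-2\pi i\ep/(\tau+k)}$
decays exponentially for $\tau\to i\infty$.
This function is holomorphic at $\tau=\infty$, so it vanishes.
If $\ep\neq0$ then its terms have essential singularities at distinct
points, which is impossible.
Thus $\al$ is fixed by every automorphism of $\C$, i.e.~$\al\in\Q$.

ii)\:
By i) there exists $N\geq1$ such that all elements of $\cV$ are Laurent series
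in $q^{1/N}$. Take $P=x^N-1$ and $g:=f^N$.
Since $f(-1/\tau)$ has period $N$, all monomials $g^aj^b$ are recurrent.
Choose $K\geq1$ with $q^Kg\in\Z[[q]]$.
For $0\leq a,b\leq e$, the series $q^{2Ke}g^aj^b$ lie in
$\cR_{-2Ke}\cap\Z[[q]]$ and have norm at most $B^e$, where $B$ does not depend on $e$.
If these $k=(e+1)^2$ series are linearly independent then
Proposition \ref{P:det} gives $\de\,k(k-1)/2\leq k\cdot O(e)$.
This fails for large $e$.

Hence $f$ is algebraic over $\C(j)$ and its $\Gamma$-orbit is finite.
The orbit lies in $\cV$, so $f$ is meromorphic at the cusps.
The unbounded denominators theorem applied to $\eta^{24K}f$ shows that
$f$ is a modular function. Such functions span $\cV$.

iii)\:
Let $f$ have level $N'$, a multiple of $N$.
Changing $\ell$ modulo $N$ we may assume that it is prime to $N'$.
Choose $\gamma\in\Gamma$ congruent to $\mathrm{diag}(\ell,\ell^{-1})$
modulo $N'$ and let $T\in\Gamma$ be the translation by $1$.
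Then $\gamma T\equiv T^{\ell^2}\gamma$ modulo $N'$.
Thus $f\circ\gamma\circ T=e^{2\pi i\ell^2\al}f\circ\gamma$.
\end{proof}

\begin{ratthm}
For an invariant counting series $Z$ the following are equivalent:
\begin{enumerate}
\item[i)] $Z$ is finite;
\item[ii)] $Z$ is rational;
\item[iii)] $Z$ is a finite sum of products $f(\tau)g(\bt)$ of modular functions.
\end{enumerate}
In this case all exponents of $Z$ are rational numbers, and
their denominators are bounded in terms of the number $r$ of their classes.
\end{ratthm}

\begin{proof}
Propositions \ref{P:rank} and \ref{P:int} show that i) implies iii) and that
the exponents are rational.
Clearly iii) implies ii).
If $Z$ is rational then by \eqref{E:mean} the left coefficients lie in a
finite-dimensional space.
They are eigenvectors of $\tau\mapsto\tau+1$, so only finitely many eigenvalues occur.
Thus ii) implies i).

If $N$ is the denominator of an exponent then
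$(\Z/N)^{\times}$ contains at most $r$ squares by Proposition \ref{P:int}\,iii).
This holds for only finitely many $N$.
\end{proof}

The {\it energy levels} of a CFT are the distinct eigenvalues of
$H:=L_0+\bar{L}_0$.

\begin{cor}
For a modular invariant CFT $F$ the following are equivalent:
\begin{enumerate}
\item[i)] the partition function is rational;
\item[ii)] the weights lie in finitely many classes;
\item[iii)] $e^{itH}=1$ for some $t>0$;
\item[iv)] the distances between energy levels are bounded away from $0$;
\item[v)] the number of energy levels below $E$ is $O(E)$.
\end{enumerate}
If $F$ has a non-degenerate invariant bilinear form then they are also
equivalent to:
\begin{enumerate}
\item[vi)] the exponents of all OPEs $a(z,\bz)b$ together lie in finitely many classes.
\end{enumerate}
\end{cor}

\begin{proof}
The theorem shows that i) and ii) are equivalent and imply that
$h-c/24$ and $\bh-\bc/24$ are rational for all weights.
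Taking $h=\bh=0$ we see that $c,\bc$ are rational.
So the weights lie in $\frac1N\Z$ for some $N$, which gives iii).
It is clear that iii) implies iv) and iv) implies v).

The class of $h+\bh$ is that of $2h$.
If $2h\notin\Z$ then $L_{-1}$ is injective on $F_{h,\bh}$,
because a vector in the kernel would generate a finite-dimensional
$\mathfrak{sl}_2$-module.
Hence if a class other than $\Z$ contains an energy level then all its
large elements are energy levels. Thus v) implies ii).

The exponents of $z$ in OPEs have the form $h''-h-h'$, so ii) implies vi).
If the form is non-degenerate and $0\neq a\in F_{h,\bh}$ then $a(z,\bz)b$ has a
non-zero component in $F_{0,0}$ for some $b\in F_{h,\bh}$. Its exponent is $-2h$.
So vi) implies ii).
\end{proof}

\section{Currents}
\label{S:curr}

We extend the rationality theorem to theories like $V(T)$, whose weights are
irrational only because of abelian currents.

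\medskip

Let $F$ be a simple unitary CFT with a convergent partition function $Z$.
Choose orthonormal Hermitian currents, $d$ in $F_{1,0}$ and $\bar{d}$ in $F_{0,1}$,
that generate a Heisenberg algebra. Then
$$
F\; =\;\bigoplus_{\la\in\Lambda}M(\la)\otimes\Omega_{\la},
\qquad \Omega_{\la}\neq0,
$$
where $M(\la)$ is the Fock space of charge
$\la=(\la_L,\la_R)\in\R^d\times\R^{\bar{d}}$.
The set $\Lambda$ is a group: conjugation reverses charges, and in a simple
algebra $a(z,\bz)b\neq0$ for $a,b\neq0$.
Define $(\la,\mu):=\la_L\cdot\mu_L-\la_R\cdot\mu_R$.

The {\it reduced weights} are the eigenvalues of $L_0-\la_L^2/2$ and
$\bar{L}_0-\la_R^2/2$ on $\Omega_{\la}$.
They are non-negative by unitarity.
Let $Z_{\la}$ be the partition function of $\Omega_{\la}$ with respect to the
reduced weights and the central charges $c-d$, $\bc-\bar{d}$.
It is a counting series and
$$
Z\; =\;\eta(\tau)^{-d}\eta(\bt)^{-\bar{d}}
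\sum_{\la\in\Lambda}q^{\la_L^2/2}\bq^{\la_R^2/2}\,Z_{\la}.
$$
We call $F$ {\it modular covariant} if, for all $\tau,\bt$, the measure
$\nu_{\tau,\bt}:=\sum_{\la}Z_{\la}(\tau,\bt)\,\de_{\la}$
has polynomial growth and its Fourier transform with respect to
$e^{2\pi i(\la,\mu)}$ is $\nu_{-1/\tau,-1/\bt}$.
Evaluated on Gaussians, this is the usual transformation law of the
partition function with chemical potentials.
For $V(T)$ it is the Poisson summation formula.

\begin{thm}
Let $F$ be modular covariant and assume that the reduced weights lie in
finitely many classes.
Then $\Lambda$ is the dual of an even lattice $L$ of rank $d+\bar{d}$,
the series $Z_{\la}$ depends only on $\la+L$, and it is a finite sum of products
of modular functions.
In particular, the reduced weights are rational and
$$
Z\; =\;\eta(\tau)^{-d}\eta(\bt)^{-\bar{d}}
\sum_{\la\in\Lambda/L}Z_{\la}
\sum_{\mu\in\la+L}q^{\mu_L^2/2}\bq^{\mu_R^2/2}.
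$$
\end{thm}

\begin{proof}
Let $P$ vanish at $e^{2\pi i\al}$ and $e^{2\pi i\be}$ for all exponents
$\al,\be$ of all $Z_{\la}$.
Then $\sum_kp_k\,\nu_{\tau+k,-1/\bt}=0$.
The Fourier transform of this identity, and of its analogue in the second
variable, shows that every $Z_{\la}$ is recurrent.

For $t>0$, both $\nu_{it,it}$ and its Fourier transform are positive.
Testing against narrow Gaussians centered at $\la$ and at $0$ gives
$Z_{\la}(it,it)\leq Z_0(it,it)$.
Write all $Z_{\la}$ in the form \eqref{E:blocks} with $\al_i,\be_i$ taken
from one finite set. This is possible because the reduced weights are non-negative.
Taking $e^{-2\pi t}=\theta$ we see that the numbers $|\Phi_i|$ are bounded
independently of $\la$.
Proposition \ref{P:minor} with $k=1$ shows that $\Omega_{\la}$
contains a non-zero vector of energy at most $(\la_L^2+\la_R^2)/2+E_0$,
where $E_0$ does not depend on $\la$.
There are only finitely many independent states below any energy.
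Hence $\Lambda$ is discrete.

Let $L:=\{\mu\mid(\mu,\Lambda)\subset\Z\}$.
The Fourier transform of a measure supported on $\Lambda$ is $L$-periodic.
Thus $L\subset\Lambda$ and $Z_{\la+\mu}=Z_{\la}$ for $\mu\in L$.
In particular, $L$ is discrete. So $\Lambda$ has full rank and is dual to $L$.
For $\mu\in L$, the equality $Z_{\mu}=Z_0$ shows that $\Omega_{\mu}$ contains a vector
of weights $\mu_L^2/2,\mu_R^2/2$. Hence $L$ is even.

By Poisson summation, $Z_{\la}(-1/\tau,-1/\bt)$ is a linear combination of
the finitely many series $Z_{\la'}$, $\la'\in\Lambda/L$.
Now Propositions \ref{P:rank} and \ref{P:int} apply.
Since $Z_0$ contains the vacuum, $c$ and $\bc$ are rational, and so are the
reduced weights.
\end{proof}

\section{The Chiral Algebra}
\label{S:chiral}

We prove that a module of a unitary vertex operator algebra cannot be much
smaller than the algebra, and use this to bound the number of primary fields.

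\medskip

For strongly rational algebras with positive weights, quantum dimensions are
at least $1$, see \cite{DJX}.
The next estimate is weaker but needs no finiteness assumption.
It is a quantitative form of the Reeh--Schlieder property.
For unitary vertex operator algebras we refer to \cite{CKLW}.

\begin{prop}
\label{P:size}
Let $A$ be a unitary vertex operator algebra with $A_0=\C1$ and $M$ a unitary
$A$-module with lowest weight $h$.
Then $\dim A_{\leq n}\leq2\dim M_{\leq h+n}$ for any $n\in\N$.
\end{prop}

\begin{proof}
Write $a(z)=\sum_ka_kz^{-k-d}$ for $a\in A_d$.
Choose an orthonormal basis $a^s$ of the quasi-primary vectors of positive
weight such that $a^s\in A_{d_s}$ and $(a^s_k)^*=a^s_{-k}$.
The vectors $1$ and $L_{-1}^la^s$ form a basis of $A$.
Consider the tuples of a real number $t$ and real polynomials $Q_s$
of degree at most $n-d_s$.
They form a real vector space of dimension $\dim A_{\leq n}$.
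For such a tuple, define operators on $M$ by
$$
X_k\; :=\; t\,\de_{k,0}+\sum_sQ_s(ik)\,a^s_k,
\qquad k\in\Z.
$$
Then $X_k^*=X_{-k}$. Let $m\in M_h$ be a unit vector.
It suffices to show that the tuple vanishes if $X_{-k}m=0$ for $0\leq k\leq n$.

The function $p(k):=\langle m,[X_k,X_{-k}]m\rangle$ is odd,
and $p(k)=\|X_{-k}m\|^2$ for $k>0$.
So it vanishes for $|k|\leq n$.
For $a\in A_d$ and $b\in A_{d'}$ we have
$$
[a_k,b_{-k}]\; =\;\sum_{l=0}^{d+d'-1}\binom{k+d-1}{l}\,(a_{(l)}b)_0.
$$
If $a=a^s$ and $b=a^{s'}$ then $a_{(d+d'-1)}b=\langle a_{-d'}1,b\rangle1=\de_{s,s'}1$,
because $a_{-d'}1$ is either $0$, or $a$, or in the image of $L_{-1}$.

Suppose that some $Q_s$ is non-zero, and let $e\leq n$ be the maximum of
$d_s+\deg Q_s$.
Then $p$ is a polynomial of degree at most $2e-1$.
Only the terms with $s=s'$ and $d_s+\deg Q_s=e$ contribute to the coefficient
of $k^{2e-1}$. Each contributes the square of the leading coefficient of $Q_s$
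divided by $(2d_s-1)!$.
Thus $p\neq0$, although it has $2n+1$ zeros.
This contradiction shows that all $Q_s$ vanish. Then $t=0$ as well.
\end{proof}

Let $F$ be a simple unitary CFT.
Its {\it chiral algebras} $A:=\bigoplus_hF_{h,0}$ and
$\bar{A}:=\bigoplus_{\bh}F_{0,\bh}$ are unitary vertex operator algebras, see \cite{AMT}.
For an $A$-module $M$, let $\chi_M:=\tr_Mq^{L_0-c/24}$.
We say that $A$ has {\it Cardy growth} if
$t\log\chi_A(it)\to\pi c/12$ for $t\to0$.

\begin{thm}
Let $F$ be a simple unitary modular invariant CFT whose weights lie in
finitely many classes.
\begin{enumerate}
\item[i)]
If $A$ has Cardy growth then $s:=\lim_{t\to0}e^{-\pi c/12t}\chi_A(it)$ exists and is positive,
and $F$ is a direct sum of at most $4/s^2$ irreducible $A\otimes\bar{A}$-modules.
\item[ii)]
If no weight satisfies $0<h<c/24$ then $A$ has Cardy growth.
\end{enumerate}
\end{thm}

\begin{proof}
The character $\chi_A$ is a left coefficient of $Z$.
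By Proposition \ref{P:rank}, $\chi_A(-1/\tau)$ is a linear combination of left
coefficients. So its leading term is $bq^{h_0-c/24}$ for some weight $h_0$, and
$$
\chi_A(it)\;\sim\; b\,e^{2\pi(c/24-h_0)/t}
\qquad (t\to0).
$$
Thus $b>0$, and Cardy growth means that $h_0=0$.

ii)\:
If $c=0$ then $L_0=0$ and there is nothing to prove.
If $c>0$ then $\chi_A(it)\to\infty$. Hence $h_0<c/24$ and so $h_0=0$.

i)\:
We have $s=b$. This is the coefficient of $q^{-c/24}\bq^{-\bc/24}$ in
$Z(-1/\tau,\bt)=Z(\tau,-1/\bt)$.
Therefore $e^{-\pi\bc/12t}\chi_{\bar{A}}(it)$ also tends to $s$.
By unitarity, $F$ is an orthogonal sum of irreducible
$A\otimes\bar{A}$-modules, and these are tensor products $M\otimes\bar{M}$ of unitary modules.
Let $h,\bh$ be the lowest weights of $M,\bar{M}$.
Multiplying the inequality of Proposition \ref{P:size} by $e^{-2\pi tn}$ and
summing over $n$ we get $\chi_M(it)\geq\frac12e^{-2\pi th}\chi_A(it)$,
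and likewise for $\bar{M}$.
So each summand contributes at least $s^2/4$ to the lower limit of
$e^{-\pi(c+\bc)/12t}Z(it,it)$ for $t\to0$.
By modular invariance this limit is $\dim F_{0,0}=1$.
\end{proof}

\section{Rational Models and OPE-Algebras}
\label{S:opea}

We show that the locality axiom of OPE-algebras forces a rational model
to consist of simple currents.

\medskip

In an OPE-algebra any two fields have an expansion
\begin{equation}
\label{E:ope}
a(z,\bz)\,b(w,\bw)
\; =\;
\sum_{i=1}^r\frac{e^i(z,\bz,w,\bw)}{(z-w)^{h_i}(\bz-\bw)^{\bh_i}}
\end{equation}
such that, for any vector $v$, the series $e^iv$ is a finite sum of
products of a monomial with a power series \cite{KO,R}.

Let $A,\bar{A}$ be strongly rational vertex operator algebras.
Their module categories $\cC,\bar{\cC}$ are modular \cite{H}.
A braided equivalence $\Psi:\cC\to\bar{\cC}$ defines a {\it rational model}
$F=\bigoplus_XX\otimes\Psi(X)'$, where $X$ runs over the irreducible $A$-modules
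and the prime denotes the contragredient, see \cite{HK} for $\Psi=\mathrm{id}$.
On any three summands, its state-field correspondence has the form
$\sum_{\kappa}\cY_{\kappa}(z)\otimes\bar{\cY}_{\kappa}(\bz)$, where
$\cY_{\kappa}$ and $\bar{\cY}_{\kappa}$ are bases of the two spaces of intertwining operators.

\begin{thm}
If the fields of a rational model satisfy \eqref{E:ope} then every irreducible
$A$-module is a simple current.
\end{thm}

\begin{proof}
A matrix coefficient of $a(z,\bz)b(w,\bw)$ between homogeneous vectors is
homogeneous in $z,w$ and in $\bz,\bw$.
Keep only the terms of this bidegree in \eqref{E:ope}.
Then finitely many terms of each $e^i$ remain.
So for fixed $\bz,\bw$ the matrix coefficient is a finite linear combination of
functions $z^{\al}w^{\be}(z-w)^{\gamma}$.

On the other hand, it equals $\sum_{\kappa}G_{\kappa}(z,w)\,\bar{G}_{\kappa}(\bz,\bw)$.
Here $G_{\kappa}$ and $\bar{G}_{\kappa}$ are matrix coefficients of products of
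two intertwining operators, and these products run over bases of the left and right
spaces of conformal blocks.
Varying $\bz,\bw$ and the right-moving vectors we can solve for each
$G_{\kappa}$.
Thus all left conformal blocks are linear combinations of the functions
$z^{\al}w^{\be}(z-w)^{\gamma}$, and their monodromy group is abelian.
This monodromy is the action of the pure braid group on
$\Hom(X\otimes Y\otimes W,U)$.
Let $\cM_{X,Y}$ denote the double braiding.
We conclude that $\cM_{X,Y}\otimes1$ and $1\otimes\cM_{Y,W}$
commute for all $X,Y,W\in\cC$.

Let $X,Y$ be irreducible.
On $X\otimes Y\otimes Y'\otimes W$, the double braiding
$\cM_{Y\otimes Y',W}$ is the braid $\si_3\si_2^2\si_3$.
So it commutes with $\cM_{X,Y}=\si_1^2$.
Take the partial trace over $W$, multiply by $\dim W$, and sum over all
irreducible $W$.
Since $\cC$ is modular, this turns $\cM_{Y\otimes Y',W}$ into a non-zero
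multiple of the projection of $Y\otimes Y'$ onto its summand $A$,
see \cite[section 3.1]{BK}.
Hence $\cM_{X,Y}\otimes1$ preserves the irreducible summand $X\otimes A$ of
$X\otimes Y\otimes Y'$ and acts on it by a scalar.
By rigidity, $\cM_{X,Y}$ is a scalar.

It follows that $\cM_{X,Y\otimes Y'}$ is a scalar.
It is the identity on $X\otimes A$, so it is the identity.
This holds for all irreducible $X$.
By modularity, $Y\otimes Y'$ is a multiple of $A$.
Since $A$ occurs only once in it, $Y\otimes Y'=A$.
\end{proof}

In particular, the diagonal unitary minimal models with $c>0$ and the diagonal
$SU(2)$ WZW-models of level at least $2$ are not OPE-algebras.

\end{document}
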